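\documentclass[12pt,reqno]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\be}{\boldsymbol{\beta}}
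\newcommand{\ga}{\boldsymbol{\gamma}}
\newcommand{\ve}{\varepsilon}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\major}{\mathfrak{M}}
\newcommand{\minor}{\mathfrak{m}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Xns}{X_{\mathrm{sm}}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title[Singular intersections of quadrics]{Rational points on singular
intersections of many quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the smooth Hasse principle, weak approximation and the
Hardy--Littlewood formula for every system of $r$ quadratic forms whose
non-trivial rational linear combinations all have rank exceeding $4r$.
For the asymptotic formula this bound is best possible. We also show that
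$r$ quadratic forms in $4r+1$ variables have a common zero over any
totally imaginary number field without small residue fields.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a number field, and let $\bQ=(Q_1,\dots,Q_r)$ be a system of
quadratic forms in $n$ variables over $k$, with zero locus
$X\subset\PP^{n-1}$. We call a zero \emph{non-singular} if the Jacobian
matrix has rank $r$ there, and we denote the open set of such zeros by
$\Xns$. Our aim is to establish local-to-global principles for $\Xns$ under
hypotheses which allow $X$ to be very singular.

Put $Q_{\be}=\beta_1Q_1+\cdots+\beta_rQ_r$. The forms $Q_{\be}$ with
$\be\in k^r$ make up the \emph{rational pencil}, and we set
\[
\rho(\bQ)=\min\{\rank (Q_{\be}):\ \be\in k^r,\ \be\ne\0\}.
\]
A hypothesis on $\rho(\bQ)$ is particularly useful, since its failure
produces a rational linear space of small codimension on which one of the
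equations disappears.

Suppose for the moment that $k=\QQ$. Refining the method of Birch
\cite{birch}, Schmidt \cite{schmidt} obtained the Hardy--Littlewood
asymptotic formula when $\rho(\bQ)>2r^2+3r$. This was relaxed to
\[
\rho(\bQ)>2r^2+2r
\]
by Dietmann \cite{dietmann} and Schindler \cite{schindler}. There are also
two results in which the dependence on $r$ is linear, but these ask for
more. Rydin Myerson \cite{RM} requires that $\rank(Q_{\be})>8r$ for every
non-zero \emph{real} vector $\be$. Kim and Yeon \cite{KY} have very
recently reached $n\ge 4r+1$, on the assumption that $X$ is a non-singular
complete intersection.

The rational pencil can behave quite differently from the real one. Let
$L$ be a totally real field of degree $r$, with integral basis
$\xi_1,\dots,\xi_r$, and let $q$ be a non-singular quadratic form in $9$
variables over $L$. Restrict the forms $\Tr(\xi_iq)$ to a subspace of
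$L^9\cong\QQ^{9r}$ of codimension $2r$. The resulting system has
$5r\le\rho(\bQ)\le 7r$, while its real pencil is spanned by forms of rank at
most $9$. None of the results above applies when $r\ge3$. Our first theorem
covers all such systems.

\begin{theorem}\label{t:hasse}
Let $k$ be a number field and suppose that $\rho(\bQ)\ge 4r+1$. Then
$\Xns(k)$ is dense in $\prod_v\Xns(k_v)$. In other words, $\Xns$ satisfies
the Hasse principle and weak approximation.
\end{theorem}

This comes from an asymptotic formula. Let
$f_1,\dots,f_r\in\ZZ[x_1,\dots,x_n]$ be quadratic polynomials with leading
forms $Q_1,\dots,Q_r$. Fix a smooth function $\omega:\RR^n\to\RR_{\ge0}$ of
compact support, not identically zero, and put
\[
N_\omega(P)=\sum_{\substack{\x\in\ZZ^n\\ \f(\x)=\0}}\omega(\x/P).
\]

\begin{theorem}\label{t:count}
Suppose that $k=\QQ$ and $\rho(\bQ)\ge 4r+1$. Then there exists $\Delta>0$
such that
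\[
N_\omega(P)=\fS\fI P^{n-2r}+O(P^{n-2r-\Delta}),
\]
where the singular series $\fS$ and the singular integral $\fI$ converge
absolutely. We have $\fS>0$ if $\f$ has a non-singular zero in $\ZZ_p^n$
for every prime $p$, and $\fI>0$ if $\omega$ is positive at a non-singular
real zero of $\bQ$.
\end{theorem}

For no value of $r$ can one replace $4r+1$ by $4r$ in
Theorem~\ref{t:count}. With $L$ as above, the forms
$\Tr(\xi_i(x_1x_2-x_3x_4))$ on $L^4$ have $n=\rho(\bQ)=4r$. Each point of
$\PP^1(L)$, of height $H$ relative to $L$, gives a lattice of integral
zeros of rank $2r$ and determinant $O(H^2)$, namely the $2\times2$ matrices
whose rows lie on the corresponding line. By Schanuel's theorem
\cite{schanuel} the number of points with $H\le Y$ has order $Y^2$. Summing
over $H\le P^{1/2}$ we find that $N_\omega(P)\gg P^{n-2r}\log P$ whenever
$\omega(\0)>0$.

Both theorems are special cases of a geometric criterion. Write
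\[
B_{\be}(\x,\y)=Q_{\be}(\x+\y)-Q_{\be}(\x)-Q_{\be}(\y)=\x^TA_{\be}\y .
\]
A \emph{null triple} will mean a triple of linear subspaces
$W\subset\overline{k}^{\,r}$ and $U,U'\subset\overline{k}^{\,n}$ such that
$B_{\be}(\x,\y)=0$ for all $(\be,\x,\y)\in W\times U\times U'$. We define
\begin{equation}\label{eq:kappa}
\kappa(\bQ)=\min\frac{\codim U+\codim U'}{\dim W},
\end{equation}
where the minimum is over null triples with $W\neq 0$. For given $W$ the
least value of the numerator is the non-commutative rank of $W$ (see Fortin
and Reutenauer \cite{FR}). Taking $U=0$ shows that $\kappa(\bQ)\le n/r$, and
$\kappa(\bQ)$ is positive precisely when the forms are linearly independent.

\begin{theorem}\label{t:general}
The conclusions of Theorems \ref{t:hasse} and \ref{t:count} hold whenever
$\kappa(\bQ)>4$.
\end{theorem}

To apply this one needs lower bounds for $\kappa(\bQ)$. The group
$\mathrm{SL}_r\times\mathrm{SL}_n$ acts on systems of forms. We say that
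$\bQ$ is \emph{semistable} if $J(\bQ)\ne0$ for some homogeneous invariant
$J$ of positive degree with integer coefficients.

\begin{theorem}\label{t:kappa}
Suppose that $Q_1,\dots,Q_r$ are linearly independent. Then the rational
pencil has a basis whose ranks $\rho_1,\dots,\rho_r$ satisfy
\[
\frac1{\kappa(\bQ)}\le\frac1{\rho_1}+\cdots+\frac1{\rho_r}.
\]
In particular $\kappa(\bQ)\ge\rho(\bQ)/r$. Moreover, every semistable
system has $\kappa(\bQ)=n/r$.
\end{theorem}

Theorems \ref{t:hasse} and \ref{t:count} follow at once from the last two
results. We see that the rational pencil may even contain forms of rank
$5$, provided that $\sum 1/\rho_i<1/4$ for each of its bases. Non-singular
complete intersections are semistable (see \cite[\S3]{DW}), and so we also
recover the range $n\ge4r+1$ of Kim and Yeon, over any number field.

Our final result has no geometric hypothesis. If $k$ is totally imaginary,
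the analogue of Artin's conjecture asserts that any $r$ quadratic forms in
$4r+1$ variables have a non-trivial common zero over $k$. This follows from
the Hasse--Minkowski theorem when $r=1$, and is due to Colliot-Th\'el\`ene,
Sansuc and Swinnerton-Dyer \cite[Theorem~C]{CTSSD} when $r=2$. For general
$r$, the arguments of Leep \cite{leep} and Martin \cite{martin} need
$2r^2+O(r)$ variables. Over a $p$-adic field, Heath-Brown \cite{HB} has
shown that $4r+1$ variables are enough once the residue field is large. We
prove the global counterpart of his theorem.

\begin{theorem}\label{t:artin}
Let $k$ be a totally imaginary number field in which every non-zero prime
ideal has norm at least $(500r)^{4r}$. Then any $r$ quadratic forms over
$k$ in $n\ge4r+1$ variables have a non-trivial common zero in $k^n$.
\end{theorem}

The hypothesis holds, for example, if $k$ contains a root of unity of
sufficiently large prime order. The number $4r+1$ is optimal, as one sees
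from $r$ copies of an anisotropic quaternary form in disjoint variables. We
have not been able to treat all totally imaginary fields. The condition on
the primes is used only to produce non-singular local zeros.

\begin{notation}
We write $e(t)=\exp(2\pi it)$, and $\langle t\rangle$ for the distance from
$t$ to the nearest integer. The maximum norm and the Euclidean norm of a
vector are $|\x|$ and $\|\x\|$. Implied constants, and constants named
$C_0,C_1,\dots$, may depend on the polynomials, on $\omega$ and on the small
positive number $\ve$. They are independent of all other parameters unless
a subscript says otherwise.
\end{notation}

\section{Overview of the paper}\label{s:overview}

We prove Theorem \ref{t:kappa} in Section \ref{s:geom}. Sections
\ref{s:volume}--\ref{s:major} are devoted to Theorem~\ref{t:general}, and
Sections \ref{s:artin} and \ref{s:lemmas} to Theorem \ref{t:artin}.

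Restriction of scalars will allow us to carry out all of the analysis over
$\QQ$. We have $N_\omega(P)=\int_{[0,1]^r}S(\al)\d\al$, where
\[
S(\al)=\sum_{\x\in\ZZ^n}\omega(\x/P)\,e(\al\cdot\f(\x)).
\]
Put $\delta=1/(2r+4)$. The major arcs $\major$ consist of those $\al$,
taken modulo $1$, for which
\[
|\al-\ba/q|\le P^{-2+\delta}
\]
for some $q\le P^\delta$ and $\ba\in\ZZ^r$ with $\gcd(q,\ba)=1$. These boxes
are disjoint for large $P$. Their complement is the set $\minor$ of minor
arcs.

Write $\kappa=\kappa(\bQ)$. The heart of the matter is the estimate
\begin{equation}\label{eq:mean}
\int_{[0,1]^r}|P^{-n}S(\al)|^{4/\kappa}\d\al\ll P^{-2r+\ve},
\end{equation}
which we prove for every linearly independent system. When $\kappa>4$ the
exponent is less than $1$, and any power saving in $S(\al)$ then disposes of
the minor arcs.

Our route to \eqref{eq:mean} follows the plan of Kim and Yeon \cite{KY}. One
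bounds $S(\al)$ by the height of a lattice in $\RR^{2n}$, and uses the method
of Eskin, Margulis and Mozes \cite{EMM} to reduce a moment of this height to
an integral attached to a single subspace of $\RR^{2n}$. In \cite{KY} that
integral is estimated by means of dimension bounds which come from the
smoothness of $X$. In Section \ref{s:volume} we estimate it for an arbitrary
system. The idea is to compare the set on which a matrix has prescribed
singular values with a convex body, obtained by differentiating its minors.
The long axes of this body give rise to approximate null triples, and so
$\kappa$ controls how many of them there can be at each scale.

It remains to pass from null triples, which live over $\overline{k}$, to the
rational pencil. We do this by replacing subspaces with weighted filtrations,
which descend to $k$ without loss.

\section{Geometric preliminaries}\label{s:geom}

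The null triples of given dimensions form a closed subvariety of a product
of Grassmannians, defined over $k$. Hence $\kappa(\bQ)$ may be computed over
$\CC$, using any embedding of $k$.

A \emph{weighting} consists of bases $\e_1,\dots,\e_n$ of
$\overline k^{\,n}$ and $\bb_1,\dots,\bb_r$ of $\overline k^{\,r}$, together
with non-negative real numbers $w_1,\dots,w_n$ and $c_1,\dots,c_r$, such that
\begin{equation}\label{eq:weight}
B_{\bb_l}(\e_i,\e_j)\ne0\quad\Longrightarrow\quad w_i+w_j\ge c_l .
\end{equation}
It is \emph{rational} if both bases are defined over $k$. We put
$w=\sum w_i$ and $c=\sum c_l$, and we associate to the weighting the
filtrations
\[
U_t=\Span\{\e_i:w_i\le t\},\qquad W_t=\Span\{\bb_l:c_l>t\}\qquad(t\in\RR).
\]
The next result is an instance of Kempf's uniqueness argument \cite{kempf}.
Derksen \cite{derksen} uses Kempf's theory in much the same way, to show that
the $G$-stable rank of a tensor does not depend on the ground field.

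\begin{lemma}\label{l:descent}
Let $\lambda>0$. If there is a weighting with $w<\lambda c$, then there is a
rational weighting with $w<\lambda c$.
\end{lemma}

\begin{proof}
The filtrations determine the weights up to order. Moreover
\eqref{eq:weight} says exactly that $(W_{s+t},U_s,U_t)$ is a null triple for
all $s,t$. Thus we may replace the bases by any others which are adapted to
the same filtrations.

By scaling, there are weightings with $\lambda c-w\ge1$. Among these we
minimise $\sum w_i^2+\sum c_l^2$. For fixed bases the permitted weights form a
closed convex polyhedron, which depends only on the set of $(l,i,j)$ with
$B_{\bb_l}(\e_i,\e_j)\ne0$. There are finitely many such sets, so the minimum
is attained.

Suppose that two weightings attain it. Any two finite chains of subspaces in
a vector space have a common adapted basis, so we may assume that the two
weightings have the same bases. Their weight vectors then lie in the same
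polyhedron, and must coincide by strict convexity. The minimising filtrations
are therefore unique. Since $\bQ$ is defined over $k$, they are stable under
$\mathrm{Gal}(\overline k/k)$, and so have adapted bases defined over $k$.
\end{proof}

For matrices $M_1\in\mathrm{GL}_r$ and $M_2\in\mathrm{GL}_n$, an invariant $J$
of degree $D$ obeys the rule
\begin{equation}\label{eq:invariant}
J(M_1\bQ\circ M_2)=(\det M_1)^{D/r}(\det M_2)^{2D/n}J(\bQ),
\end{equation}
in which both exponents are integers if $J\neq0$.

\begin{proof}[Proof of Theorem \ref{t:kappa}]
Let $(W,U,U')$ attain the minimum $\kappa$ in \eqref{eq:kappa}. Choose a
basis $\e_1,\dots,\e_n$ containing bases of $U$ and of $U'$, and let $w_i$ be
the number of these two spaces which do not contain $\e_i$. Choose a basis
$\bb_1,\dots,\bb_r$ containing a basis of $W$, and put $c_l=2$ if
$\bb_l\in W$ and $c_l=0$ otherwise. If $w_i+w_j\le1$, then one of $\e_i,\e_j$
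lies in $U$ and the other in $U'$. Hence we have a weighting, and it satisfies
\begin{equation}\label{eq:wc}
w=\kappa\dim W=\kappa c/2,\qquad c>0.
\end{equation}

Suppose that $\bQ$ is semistable. Working in these bases, multiply the $i$th
variable by $t^{w_i}$ and divide the $l$th form by $t^{c_l}$. The new system
has coefficients in $\overline k[t]$, so that \eqref{eq:invariant} gives
$2w/n\ge c/r$. Thus $\kappa\ge n/r$, which proves the last assertion.

For the first assertion take any $\lambda>\kappa/2$. By \eqref{eq:wc} and
Lemma~\ref{l:descent} there is a rational weighting with $w<\lambda c$. Let
$\rho_l$ be the rank of $Q_{\bb_l}$ for this weighting. If $0<t<c_l$, then
$B_{\bb_l}(\e_i,\e_j)$ vanishes whenever $w_i\le t$ and $w_j<c_l-t$. Hence
\[
\rho_l\le\#\{i:w_i>t\}+\#\{j:w_j\ge c_l-t\}.
\]
Integrating over $t$ gives $c_l\rho_l\le2w$. It follows that
\[
c\le 2w\sum_{l}\frac1{\rho_l}<2\lambda c\sum_l\frac1{\rho_l},
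\]
so that $\sum1/\rho_l>1/(2\lambda)$. The sum takes only finitely many values
as the basis varies, and the result follows on letting $\lambda$ tend to
$\kappa/2$.
\end{proof}

Let $\xi_1,\dots,\xi_d$ be an integral basis of $k$, and use it to identify
$k^n$ with $\QQ^{dn}$. We write $\bQ^\flat$ for the system of $dr$ rational
quadratic forms $\Tr(\xi_aQ_l)$.

\begin{lemma}\label{l:weil}
We have $\kappa(\bQ^\flat)\ge\kappa(\bQ)$.
\end{lemma}

\begin{proof}
After linear changes of coordinates over $\CC$, the system $\bQ^\flat$ is the
union of the $d$ conjugates $\bQ^\sigma$, in disjoint sets of variables
$\x_\sigma$. The torus $(\CC^*)^d$ acts by
$\x_\sigma\mapsto t_\sigma\x_\sigma$ and
$\be_\sigma\mapsto t_\sigma^{-2}\be_\sigma$, and this preserves
$B_{\be}(\x,\y)$. Given a null triple, Borel's fixed point theorem
\cite[Theorem 10.4]{borel} provides a null triple $(W,U,U')$ of the same
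dimensions which is fixed by the torus. This is a direct sum of null triples
$(W_\sigma,U_\sigma,U'_\sigma)$ for the conjugates. It remains to add up the
inequalities
$\kappa(\bQ)\dim W_\sigma\le\codim U_\sigma+\codim U'_\sigma$.
\end{proof}

From here until the proof of the asymptotic formula is complete, $\bQ$ will be
a linearly independent system with integer coefficients, and
$\kappa=\kappa(\bQ)$.

\begin{lemma}\label{l:robust}
There is a constant $C_0>0$ with the following property. If $W\subset\RR^r$
and $U,U'\subset\RR^n$ are subspaces such that
\[
|B_{\be}(\x,\y)|\le C_0\|\be\|\,\|\x\|\,\|\y\|
\]
on $W\times U\times U'$, then $\kappa\dim W\le\codim U+\codim U'$.
\end{lemma}

\begin{proof}
The triples which violate the conclusion form a finite union of products of
real Grassmannians, which is compact. The norm of the restricted trilinear
form is a continuous function on this set. It never vanishes, by
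\eqref{eq:kappa}, and so it has a positive minimum.
\end{proof}

\section{A volume estimate}\label{s:volume}

We begin by showing that a set defined by polynomial inequalities cannot be
much larger than the largest of its linearisations.

\begin{lemma}\label{l:linearise}
Let $p_1,\dots,p_N$ be real polynomials in $r$ variables, of degree at most
$d$, among which are the $r$ coordinate functions. Let $E$ be a non-empty
measurable set on which $|p_i|\le1$ for all $i$. For $\be\in E$ put
\[
\cK(\be)=\{\ga\in\RR^r:\ |\ga\cdot\nabla p_i(\be)|\le1\text{ for all }i\}.
\]
Then $\meas(E)\ll_{N,d}\sup_{\be\in E}\meas(\cK(\be))$.
\end{lemma}

\begin{proof}
Denote the supremum by $V$. Given $\be\in E$, choose $r$ of the polynomials so
that the modulus $j(\be)$ of their Jacobian determinant is maximal. Then
$j(\be)\ge1$. By Cramer's rule, each $\nabla p_i(\be)$ is a linear combination
of the chosen gradients with coefficients in $[-1,1]$. Hence $\cK(\be)$
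contains a parallelepiped of measure $(2/r)^r/j(\be)$, and so $j(\be)\gg 1/V$.

Let $E'$ be the part of $E$ on which a given choice is maximal. The chosen
polynomials map $E'$ into $[-1,1]^r$. By B\'ezout's theorem, any point has at
most $d^r$ preimages at which the Jacobian is non-zero. Therefore
$\int_{E'}j(\be)\d\be\le(2d)^r$, which gives $\meas(E')\ll_d V$. We conclude by
summing over the choices.
\end{proof}

Now let $L\subset\RR^n\times\RR^n$ be a subspace of dimension $m$, with its
Euclidean norm. For $\be\in[0,1]^r$ we consider the map
\[
\pi_{\be}:L\to\RR^n,\qquad \pi_{\be}(\x,\y)=\y+A_{\be}\x .
\]
Let $\sigma_1\ge\sigma_2\ge\cdots$ be its singular values, with $\sigma_i=0$
for $i>\min(m,n)$. Note that $\sigma_1\ll1$. For $T\ge2$ we put
\[
D(\be)=\prod_{i}\max(1,T\sigma_i).
\]
The following bound is our main technical result.

\begin{lemma}\label{l:onestep}
Uniformly in $L$ and $T\ge 2$, we have
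\[
\int_{[0,1]^r}D(\be)^{-2/\kappa}\d\be\ll(\log T)^n\,T^{-r+(n-m)/\kappa}.
\]
\end{lemma}

\begin{proof}
Write $s_i=\max(\sigma_i,1/T)$ and $\nu(t)=\#\{i:\sigma_i>t\}$. We divide
$[0,1]^r$ into $O((\log T)^n)$ measurable sets $E$, on each of which
$\nu=\nu(1/T)$ is constant and every $s_i$ varies by a factor at most $2$. In
particular $D(\be)$ varies by a bounded factor on $E$.

Fix orthonormal bases of $L$ and $\RR^n$. For $1\le a\le\min(m,n)$, each
$a\times a$ minor of $\pi_{\be}$ is a polynomial in $\be$ of degree at most $n$,
and has modulus at most $\sigma_1\cdots\sigma_a$. We apply Lemma
\ref{l:linearise} to the coordinate functions and to all of these minors, those
of size $a$ being divided by $\sup_E(s_1\cdots s_a)$. It will then suffice to
prove that
\begin{equation}\label{eq:goal}
\meas(\cK(\be))\ll T^{-r+(n-m)/\kappa}D(\be)^{2/\kappa}\qquad(\be\in E).
\end{equation}

Fix $\be\in E$. Choose orthonormal bases $\z_j=(\x_j,\y_j)$ of $L$ and $\bv_i$
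of $\RR^n$ in which $\pi_{\be}$ has matrix $(\sigma_i\delta_{ij})$. Let
$\ga\in\cK(\be)$. The derivative of $\pi_{\be}$ in the direction $\ga$ has matrix
\[
g_{ij}=B_{\ga}(\bv_i,\x_j)\qquad(1\le i\le n,\ 1\le j\le m).
\]
We claim that
\begin{equation}\label{eq:entries}
g_{ij}\ll s_{\min(i,j)}.
\end{equation}
An orthogonal change of bases replaces the minors of size $a$ by bounded linear
combinations of them. Thus, in the new bases, every such minor still has
derivative $O(s_1\cdots s_a)$ in the direction $\ga$. We argue by induction on
$a=\min(i,j,\nu+1)$, noting that $s_a=s_{\min(i,j)}$ and that $\sigma_l=s_l$ for
$l<a$. The minor with rows $1,\dots,a-1,i$ and columns $1,\dots,a-1,j$ has
derivative
\[
\sigma_1\cdots\sigma_{a-1}
\Big(g_{ij}+\delta_{ij}\sigma_i\sum_{l<a}\frac{g_{ll}}{\sigma_l}\Big).
\]
Hence the expression in brackets is $O(s_a)$. We have $\sigma_i\le s_a$, and
$g_{ll}\ll\sigma_l$ for $l<a$ by the induction hypothesis. This proves
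\eqref{eq:entries}.

Next let $1/T\le t\le1/2$, and put
\[
U=\Span\{\x_j:j>\nu(t)\},\qquad U'=\Span\{\bv_i:i>\nu(t)\}.
\]
If $\z=(\x,\y)$ is in the span of the $\z_j$ with $j>\nu(t)$, then
$\|\y+A_{\be}\x\|\le\frac12\|\z\|$, whence $\|\z\|\ll\|\x\|$. It follows that
$\dim U=m-\nu(t)$. Since $s_{\min(i,j)}\le t$ for $i,j>\nu(t)$, it also follows
from \eqref{eq:entries} that
\begin{equation}\label{eq:small}
|B_{\ga}(\x,\bv)|\le C_1t\,\|\x\|\,\|\bv\|
\qquad(\ga\in\cK(\be),\ \x\in U,\ \bv\in U').
\end{equation}

The set $\cK(\be)$ is a symmetric convex body inside $[-1,1]^r$. By John's
theorem it contains an ellipsoid centred at the origin, with semi-axes
$\ell_1,\dots,\ell_r\le\sqrt r$, such that
$\meas(\cK(\be))\ll\ell_1\cdots\ell_r$. Put $C_2=\max(C_1/C_0,2\sqrt r)$, and let
$W$ be spanned by the axes for which $\ell_a\ge C_2t$. Then $\cK(\be)$ contains
the ball of radius $C_2t$ in $W$. By \eqref{eq:small} we may apply Lemma
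\ref{l:robust} to $(W,U,U')$, and we obtain
\[
\#\{a:\ell_a\ge C_2t\}\le\frac{n-m+2\nu(t)}{\kappa}.
\]
We integrate this over $[1/T,1/2]$ with respect to $\mathrm{d}t/t$. Since
$\ell_a\le C_2/2$, the outcome is
\[
\sum_{a=1}^r\log\max\Big(1,\frac{T\ell_a}{C_2}\Big)
\le\frac{(n-m)\log(T/2)+2\log D(\be)}{\kappa}.
\]
This yields \eqref{eq:goal}, and the lemma follows.
\end{proof}

\section{Heights of lattices}\label{s:lattice}

For $T>0$ and $\al\in\RR^r$ we define linear maps of $\RR^n\times\RR^n$ by
\[
g_T(\x,\y)=(T^{-1/2}\x,T^{1/2}\y),\qquad u_{\al}(\x,\y)=(\x,\y+A_{\al}\x).
\]
They satisfy $g_Tu_{\al}=u_{T\al}g_T$. The lattice
\[
\Lambda_T(\al)=g_Tu_{\al}\ZZ^{2n}
\]
depends only on $\al$ modulo $1$, since $A_{\al}$ is integral when
$\al\in\ZZ^r$. The \emph{height} $H(\Lambda)$ of a lattice
$\Lambda\subset\RR^{2n}$ is the maximum of $1/\det\Gamma$ over its primitive
sublattices $\Gamma$ of all ranks, with the convention that $\det\{\0\}=1$. The
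proof of the next lemma is a form of the argument in \cite[\S5]{EMM}. For
non-singular $X$ one may compare the main moment estimate in \cite[\S2]{KY}.

\begin{lemma}\label{l:moment}
For $P\ge1$ we have
\[
\int_{[0,1]^r}H(\Lambda_{P^2}(\al))^{2/\kappa}\d\al\ll P^{2n/\kappa-2r+\ve}.
\]
\end{lemma}

\begin{proof}
Let $T\ge2$ and write $h_{\be}=g_Tu_{\be}$ for $\be\in[0,1]^r$. For
$\z=(\x,\y)$ in a subspace $L$ of dimension $m$ we have
\[
T\|h_{\be}\z\|^2=\|\x\|^2+T^2\|\pi_{\be}\z\|^2
\asymp\|\z\|^2+T^2\|\pi_{\be}\z\|^2 .
\]
Thus $h_{\be}$ multiplies volumes in $L$ by a factor of order $T^{-m/2}D(\be)$.
Lemma~\ref{l:onestep} now shows that
\begin{equation}\label{eq:single}
\int_{[0,1]^r}\det(h_{\be}\Gamma)^{-2/\kappa}\d\be
\ll(\log T)^nT^{n/\kappa-r}(\det\Gamma)^{-2/\kappa}
\end{equation}
for every discrete subgroup $\Gamma\subset\RR^{2n}$.

Choose $\Omega=\Omega(T)\ge1$ so that each $h_{\be}$ changes volumes, in every
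dimension, by a factor between $1/\Omega$ and $\Omega$. Put
$\eta=1/(2\Omega^2)$. For $\Gamma$ of rank $m$ let
\[
F(\Gamma)=\eta^{m(2n-m)}/\det\Gamma,
\]
and let $H^*(\Lambda)$ be the maximum of $F$ over the primitive sublattices of
$\Lambda$. Then $H^*\le H\ll_TH^*$. Call a primitive sublattice
$\Gamma\subset\Lambda$ \emph{relevant} if $F(\Gamma)\ge\Omega^{-2}H^*(\Lambda)$.
For each $\be$ we have $H^*(h_{\be}\Lambda)=F(h_{\be}\Gamma)$ for some relevant
$\Gamma$.

There is at most one relevant sublattice of each rank $m$. For suppose that
$\Gamma_1\ne\Gamma_2$ were two such. Let $\Gamma_-$ be their intersection and
$\Gamma_+$ the primitive sublattice which they span. These have ranks $m-l$ and
$m+l$ for some $l\ge1$, and
$\det\Gamma_-\det\Gamma_+\le\det\Gamma_1\det\Gamma_2$ by
\cite[Lemma 5.6]{EMM}. This leads to the contradiction
\[
H^*(\Lambda)^2\ge F(\Gamma_-)F(\Gamma_+)
\ge\eta^{-2l^2}F(\Gamma_1)F(\Gamma_2)\ge4H^*(\Lambda)^2 .
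\]

Summing \eqref{eq:single} over the relevant sublattices, of which there are at
most $2n+1$, we obtain
\[
\int_{[0,1]^r}H^*(h_{\be}\Lambda)^{2/\kappa}\d\be
\le C_3(\log T)^nT^{n/\kappa-r}H^*(\Lambda)^{2/\kappa},
\]
where $C_3$ is independent of $T$ and $\Lambda$. We now fix $T$ so large that
$C_3(\log T)^n\le T^{\ve/2}$. Put
\[
M_j=\int_{[0,1]^r}H^*(\Lambda_{T^j}(\al))^{2/\kappa}\d\al .
\]
Since $h_{\be}\Lambda_{T^j}(\al)=\Lambda_{T^{j+1}}(\al+T^{-j}\be)$, periodicity
gives
\[
M_{j+1}=\int_{[0,1]^r}\int_{[0,1]^r}
H^*(h_{\be}\Lambda_{T^j}(\al))^{2/\kappa}\d\be\d\al
\le T^{n/\kappa-r+\ve/2}M_j .
\]
Clearly $M_0\ll1$. Finally, if $T^j\le P^2<T^{j+1}$ then
$H(\Lambda_{P^2}(\al))\ll_TH^*(\Lambda_{T^j}(\al))$, and the result follows.
\end{proof}

\section{Minor arc contribution}\label{s:minor}

As a function of $\x$, the difference
$\al\cdot\f(\x+\h)-\al\cdot\f(\x)$ is equal to $\x^TA_{\al}\h$ plus a constant.
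One Weyl differencing, followed by Poisson summation in $\x$, therefore gives
\begin{equation}\label{eq:weyl}
|S(\al)|^2\ll P^n\sum_{\substack{\h\in\ZZ^n\\|\h|\ll P}}\ \sum_{\y\in\ZZ^n}
(1+P\|\y+A_{\al}\h\|)^{-2n-1}.
\end{equation}
The double sum is $O(\sum_{\z\in\Lambda}(1+\|\z\|)^{-2n-1})$, where
$\Lambda=\Lambda_{P^2}(\al)$. If $\lambda_1,\dots,\lambda_{2n}$ are the
successive minima of $\Lambda$ and $R\ge1$, then
\[
\#\{\z\in\Lambda:\|\z\|\le R\}\ll R^{2n}\prod_{\lambda_i<1}\lambda_i^{-1}
\le R^{2n}H(\Lambda).
\]
Hence $|S(\al)|^2\ll P^nH(\Lambda_{P^2}(\al))$, and the mean value estimate
\eqref{eq:mean} follows from Lemma \ref{l:moment}. To go with it we need only a
weak pointwise bound.

\begin{lemma}\label{l:sup}
We have $S(\al)\ll P^{n-\delta/(6r)}$ for $\al\in\minor$.
\end{lemma}

\begin{proof}
Put $\theta=\delta/(2r)$. For each entry $a_{ij}$ of $A_{\al}$, Dirichlet's
theorem provides a reduced fraction $u_{ij}/q_{ij}$ with
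$q_{ij}\le P^{2-\theta}$ and $|q_{ij}a_{ij}-u_{ij}|\le P^{-2+\theta}$.

Suppose first that $q_{ij}\le P^\theta$ for all $i,j$. Since the forms are
linearly independent, there are $r$ entries which are independent integral linear
forms in $\al$. Let $q$ be the product of the corresponding $q_{ij}$ and the
modulus of the determinant of these linear forms. Then $q\ll P^{\delta/2}$ and
$\langle q\alpha_l\rangle\ll P^{-2+\delta/2}$ for each $l$. For large $P$ this
places $\al$ in $\major$.

Hence $q=q_{ij}>P^\theta$ for some $i,j$. The sum over $\y$ in \eqref{eq:weyl} is
$O((1+P\langle(A_{\al}\h)_i\rangle)^{-1})$. We sum over $h_j$ first, using the
familiar estimate from the proof of Weyl's inequality
\cite[Chapter 3]{dav}, and find that
\begin{align*}
|S(\al)|^2&\ll P^{2n-2}\sup_{b\in\RR}\sum_{|h|\ll P}
\min\big(P,\langle a_{ij}h+b\rangle^{-1}\big)\\
&\ll P^{2n-2}(P/q+1)(P+q\log P)\\
&\ll P^{2n-\theta}\log P .
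\end{align*}
This is more than we require.
\end{proof}

Assume from now on that $\kappa>4$. We write
$|S|=|S|^{1-4/\kappa}|S|^{4/\kappa}$ and combine Lemma \ref{l:sup} with
\eqref{eq:mean}, to reach the following conclusion.

\begin{lemma}\label{l:minor}
If $\kappa>4$ then there exists $\Delta_1>0$ such that
\[
\int_{\minor}|S(\al)|\d\al\ll P^{n-2r-\Delta_1}.
\]
\end{lemma}

\section{Major arc contribution}\label{s:major}

In this section we complete the proof of Theorem \ref{t:general}. Define
\[
S_q(\ba)=q^{-n}\sum_{\y\bmod q}e(\ba\cdot\f(\y)/q),\qquad
I(\ga)=\int_{\RR^n}\omega(\x)e(\ga\cdot\bQ(\x))\d\x,
\]
and
\[
\fS=\sum_{q=1}^\infty\ \sum_{\substack{\ba\bmod q\\ \gcd(q,\ba)=1}}S_q(\ba),
\qquad \fI=\int_{\RR^r}I(\ga)\d\ga .
\]
Let $q\le P$. We split the sum $S$ into residue classes modulo $q$ and replace
each of the resulting sums by an integral, as in \cite[Lemma 5.1]{birch}. The
terms of lower degree in $\f$ alter the phase in this integral by $O(|\ga|/P)$.
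Thus
\begin{equation}\label{eq:approx}
S(\ba/q+P^{-2}\ga)=P^nS_q(\ba)I(\ga)+O\big(qP^{n-1}(1+|\ga|)\big).
\end{equation}

Following a device of Birch, we read \eqref{eq:approx} backwards in order to
prove convergence.

\begin{lemma}\label{l:tails}
If $\kappa>4$ then there exists $\Delta_2>0$ such that, for $R\ge1$,
\[
\sum_{q>R}\ \sum_{\substack{\ba\bmod q\\ \gcd(q,\ba)=1}}|S_q(\ba)|
+\int_{|\ga|>R}|I(\ga)|\d\ga\ll R^{-\Delta_2}.
\]
\end{lemma}

\begin{proof}
It is enough to treat the ranges $R<q\le2R$ and $R<|\ga|\le2R$, for large $R$.
Take $P=R^{1/\delta}=R^{2r+4}$. Since $I(\0)>0$, there is a constant $C_4>0$ such
that $|I(\ga)|\gg1$ for $|\ga|\le C_4$. Distinct points $\ba/q$ with $q\le2R$ are
at least $1/(4R^2)$ apart. Hence the boxes $|\al-\ba/q|\le C_4P^{-2}$, with
$R<q\le2R$ and $\gcd(q,\ba)=1$, are disjoint and lie in $\minor$. Integrating
\eqref{eq:approx} over them, and applying Lemma \ref{l:minor}, we get
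\[
\sum_{R<q\le2R}\ \sum_{\ba}|S_q(\ba)|\ll P^{-\Delta_1}+R^{r+2}P^{-1}.
\]
The points $P^{-2}\ga$ with $R<|\ga|\le2R$ also lie in $\minor$. The case $q=1$ of
\eqref{eq:approx} therefore gives
\[
\int_{R<|\ga|\le2R}|I(\ga)|\d\ga\ll P^{-\Delta_1}+R^{r+1}P^{-1}.
\]
Both bounds are negative powers of $R$.
\end{proof}

The set $\major$ has measure $O(P^{-2r+(2r+1)\delta})$, and on it the error in
\eqref{eq:approx} is $O(P^{n-1+2\delta})$. By Lemma \ref{l:tails} we have
\[
\int_{\major}S(\al)\d\al=P^{n-2r}\big(\fS\fI+O(P^{-\delta\Delta_2}+P^{-\delta})\big).
\]
Together with Lemma \ref{l:minor}, this proves the asymptotic formula in Theorem
\ref{t:count} whenever $\kappa>4$.

Positivity follows in the standard way. By absolute convergence $\fS$ is the
product of the local densities
\[
\lim_{j\to\infty}p^{-j(n-r)}\#\{\x\bmod p^j:\f(\x)\equiv\0\bmod p^j\},
\]
and it vanishes only if one of them does. By Hensel's lemma, a non-singular zero
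in $\ZZ_p^n$ makes the density at $p$ positive. Since $I$ is integrable, Fourier
inversion gives
\[
\fI=\lim_{t\to0^+}(2t)^{-r}\int_{|\bQ(\x)|\le t}\omega(\x)\d\x .
\]
The implicit function theorem shows that this is positive if $\omega$ is positive
at a non-singular real zero.

\bigskip

We now deduce the conclusion of Theorem \ref{t:hasse} for a system over $k$ with
$\kappa(\bQ)>4$. We may take its coefficients in the ring of integers $\fo$.
Suppose that we are given a non-singular zero $\x_v\in k_v^n$ for each place $v$.
We scale these so that $\x_v\in\fo_v^n$ when $v$ is finite. Let $\Sigma$ consist of
the infinite places and all places above some finite set of rational primes. Take
$M$ to be a large power of the product of these primes, and choose $\bb\in\fo^n$
with $\bb\equiv\x_v\bmod M\fo_v^n$ for each finite $v\in\Sigma$.

Consider the polynomials $\f(\y)=\bQ^\flat(\bb+M\y)$, for
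$\y\in\fo^n\cong\ZZ^{dn}$. Their leading forms are $M^2\bQ^\flat$, so that the
asymptotic formula applies, by Lemma \ref{l:weil}. The trace pairing is
non-degenerate. Hence $(\x_v)_{v\mid p}$ is a non-singular zero of $\bQ^\flat$ for
each prime $p$, and it has the shape $\bb+M\y$ with $\y\in\ZZ_p^{dn}$. Thus
$\fS>0$. Similarly $\fI>0$ if $\omega$ is positive at $(\x_v)_{v\mid\infty}$, and we
take $\omega$ to be supported very close to this point.

For large $P$ we obtain a zero $\x=\bb+M\y$ of $\bQ$ such that $\x/(MP)$ is close to
$\x_v$ at the infinite places, and $\x$ is close to $\x_v$ at the finite places of
$\Sigma$. In particular $\x$ is non-singular. This completes the proof of Theorem
\ref{t:general}.

\section{Proof of Theorem \ref{t:artin}}\label{s:artin}

The proof rests on a dichotomy. Either the system is semistable and the circle
method applies, or some of the equations can be solved cheaply by passing to a linear
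subspace. Dietmann and Wooley \cite[\S\S3 and 4.1]{DW} use semistability in just this
way for cubic forms. We need two lemmas, whose proofs are given in the next section.

\begin{lemma}\label{l:unstable}
Suppose that $\bQ$ is not semistable. Then there are subspaces $W\subset k^r$ and
$U\subset k^n$, with
\[
\codim U<\frac nr\dim W,
\]
such that $Q_{\be}$ vanishes on $U$ for every $\be\in W$.
\end{lemma}

\begin{lemma}\label{l:local}
Suppose that $\bQ$ is semistable and that $n>4r$. Put $G=2^n(2n+1)^r$. Then
$\Xns(k_v)\ne\emptyset$ for every finite place $v$ whose residue field has more than
$(r+1)^2G^4$ elements.
\end{lemma}

Let $k$ and $r$ be as in Theorem \ref{t:artin}. We show by induction on $s\le r$ that
any $s$ quadratic forms in $m$ variables have a non-trivial zero over $k$, provided
that $4s<m\le4r+1$. The theorem follows from the case $s=r$, on setting any surplus
variables equal to zero. The case $s=0$ is trivial.

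Suppose that $s\ge1$ and that the system is not semistable. Take $W$ and $U$ as in
Lemma \ref{l:unstable}, and put $j=\dim W\ge1$. Only $s-j$ equations remain to be
solved on $U$, and
\[
\dim U>m(s-j)/s\ge4(s-j).
\]
The induction hypothesis therefore applies.

If the system is semistable, then $\kappa=m/s>4$ by Theorem \ref{t:kappa}. The
constant in Lemma \ref{l:local} satisfies $G\le2^{4r+1}(8r+3)^r\le(352r)^r$, so that
\[
(s+1)^2G^4\le4^r(352r)^{4r}<(500r)^{4r}.
\]
Hence $\Xns$ has points at every finite place. In particular it is a non-empty
variety, and so it has points at the infinite places too, these being complex. Theorem
\ref{t:general} now provides a point over $k$.

\section{Proof of Lemmas \ref{l:unstable} and \ref{l:local}}\label{s:lemmas}

We start with Lemma \ref{l:unstable}. By the Hilbert--Mumford criterion
\cite[Theorem 2.1]{GIT} there are bases $\e_i$ and $\bb_l$ over $\overline k$, and
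integers $w_i'$ and $c_l'$ with $\sum w_i'=\sum c_l'=0$, such that $w_i'+w_j'>c_l'$
whenever $B_{\bb_l}(\e_i,\e_j)\ne0$. For large $N$ the numbers $w_i=w_i'+N$ and
$c_l=c_l'+2N+1$ define a weighting with $2w<nc/r$. By Lemma \ref{l:descent} there is a
rational weighting with the same property. Its filtrations satisfy
\[
\int_0^\infty\codim U_{t/2}\d t=2w<\frac nr\,c=\frac nr\int_0^\infty\dim W_t\d t .
\]
Thus $\codim U_{t/2}<(n/r)\dim W_t$ for some $t$. Since $(W_t,U_{t/2},U_{t/2})$ is a
null triple defined over $k$, this proves Lemma \ref{l:unstable}.

\bigskip

For Lemma \ref{l:local} we use the minimisation of Birch and Lewis \cite{BL} and the
counting method of Heath-Brown \cite{HB}. Our constant is weaker than his, but the
argument below is short and treats all residue characteristics together.

Let $\pi$ be a uniformiser of $k_v$, and let $\FF$ be the residue field, with $q$
elements. Take an invariant $J$ of degree $D$ with $J(\bQ)\ne0$. Among the systems
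$M_1\bQ\circ M_2$ with coefficients in $\fo_v$, where $M_1$ and $M_2$ are invertible
over $k_v$, choose one for which the valuation of $J$ is least. We now let $\bQ$ denote
its reduction modulo $\pi$. By Hensel's lemma it suffices to find a non-singular zero of
$\bQ$ in $\FF^n$.

Suppose that $Q_{\be}$ vanishes on a subspace $U\subset\FF^n$ for all $\be$ in a
non-zero subspace $W\subset\FF^r$. After unimodular changes of basis, we may multiply
$\codim U$ of the variables by $\pi$ and divide $\dim W$ of the forms by $\pi$, without
losing integrality. By \eqref{eq:invariant} and minimality we have
$2(\codim U)/n\ge(\dim W)/r$. Since $n>4r$, it follows that
\begin{equation}\label{eq:min}
\codim U\ge2\dim W+1 .
\end{equation}

Let $V\subset\FF^n$ be a subspace with a fixed basis. For $\be\in\FF^r$ let $R(\be)$ be
the radical of the restriction of $B_{\be}$ to $V$, and put
\begin{align*}
W_1(\be)&=\{\ga\in\FF^r: B_{\ga}\text{ vanishes on }R(\be)\times R(\be)\},\\
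W_2(\be)&=\{\ga\in\FF^r: Q_{\ga}\text{ vanishes on }R(\be)\}.
\end{align*}
We say that $\be$ has \emph{type} $I$ if $I$ is a subset of the basis, of cardinality
equal to the rank of $B_{\be}$ on $V$, and $B_{\be}$ is non-degenerate on the span of
$I$. Every $\be$ has a type, since a symmetric matrix has a non-zero principal minor of
size equal to its rank. There are at most $2^n$ types.

\begin{lemma}\label{l:tangent}
Let $i\in\{1,2\}$. For given $I$ and $d$, the number of $\be$ of type $I$ with
$\be\in W_i(\be)$ and $\dim W_i(\be)\le d$ is at most $(2n+1)^rq^d$.
\end{lemma}

\begin{proof}
Cramer's rule gives vectors $\x_j(\be)$, whose entries are polynomials of degree at most
$n$ in $\be$, which form a basis for the orthogonal complement of $I$ in $V$ whenever
$B_{\be}$ is non-degenerate on the span of $I$. If $\be$ has type $I$, this complement is
$R(\be)$. Let $Z$ be the affine scheme defined by the polynomials
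$B_{\be}(\x_j(\be),\x_l(\be))$, together with the $Q_{\be}(\x_j(\be))$ if $i=2$. These
have degree at most $2n+1$, and they vanish at each $\be$ that we wish to count.

At such a point the $\x_j$ lie in the radical, so the derivatives of our polynomials in
the direction $\ga$ are just $B_{\ga}(\x_j,\x_l)$ and $Q_{\ga}(\x_j)$. The tangent space
of $Z$ is therefore $W_i(\be)$, and $\be$ lies on a geometric component of dimension at
most $d$. The degrees of all the components sum to at most $(2n+1)^r$, and an affine
variety of degree $e$ and dimension at most $d$ has at most $eq^d$ points over $\FF$.
Both of these facts are proved in \cite[\S2]{HB}, and together they give the lemma.
\end{proof}

Let $N(V)$ be the number of zeros of $\bQ$ in $V$, and put $h=\codim V$. If $\psi$ is a
non-trivial additive character of $\FF$, then
\[
N(V)=q^{n-h-r}\sum_{\be\in\FF^r}\tau(\be),\qquad
\tau(\be)=\frac1{\#V}\sum_{\x\in V}\psi(Q_{\be}(\x)).
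\]
The form $Q_{\be}$ is additive on $R(\be)$. It is therefore either zero there, or else,
in characteristic $2$, the square of a non-zero linear form. In the second case
$\tau(\be)=0$. In the first case $\be\in W_2(\be)$ and $|\tau(\be)|=q^{-\#I/2}$, where
$\be$ has type $I$. Since $R(\be)$ has codimension $h+\#I$ in $\FF^n$, we see from
\eqref{eq:min} that $\dim W_2(\be)\le(h+\#I)/2$, and that
$\dim W_2(\be)\le(h+\#I-1)/2$ if $\be\neq\0$. Applying Lemma \ref{l:tangent} and summing
over types, we conclude that
\begin{equation}\label{eq:NV}
N(V)\le Gq^{n-r-h/2},\qquad N(\FF^n)\ge q^{n-r}(1-Gq^{-1/2}).
\end{equation}

It remains to count the singular zeros, and for this we take $R(\be)$ and $W_1(\be)$ with
respect to the whole space $\FF^n$. Each singular zero lies in $R(\be)$ for some
$\be\ne\0$. We have $\be\in W_1(\be)$, so that $d=\dim W_1(\be)$ satisfies $1\le d\le r$.
The forms $Q_{\ga}$ with $\ga\in W_1(\be)$ are additive on $R(\be)$. Their common zeros in
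$R(\be)$ therefore form a linear subspace, which has codimension at least $2d+1$ in
$\FF^n$ by \eqref{eq:min}. Hence \eqref{eq:NV} shows that $R(\be)$ contains at most
$Gq^{n-r-d-1/2}$ zeros of $\bQ$. By Lemma \ref{l:tangent} there are at most $Gq^d$ vectors
$\be$ for each value of $d$. Thus there are at most $rG^2q^{n-r-1/2}$ singular zeros in
all.

It now follows from \eqref{eq:NV} that the number of non-singular zeros is at least
\[
q^{n-r}\big(1-(r+1)G^2q^{-1/2}\big).
\]
This is positive when $q>(r+1)^2G^4$, which completes the proof of Lemma \ref{l:local}.

\begin{thebibliography}{99}

\bibitem{birch}
B.J. Birch, Forms in many variables.
{\em Proc. Roy. Soc. Ser. A} {\bf 265} (1961/62), 245--263.

\bibitem{BL}
B.J. Birch and D.J. Lewis, Systems of three quadratic forms.
{\em Acta Arith.} {\bf 10} (1964/65), 423--442.

\bibitem{borel}
A. Borel, {\em Linear Algebraic Groups}. 2nd ed., GTM {\bf 126},
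Springer-Verlag, 1991.

\bibitem{CTSSD}
J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer,
Intersections of two quadrics and Ch\^atelet surfaces. I.
{\em J. reine angew. Math.} {\bf 373} (1987), 37--107.

\bibitem{dav}
H. Davenport, {\em Analytic Methods for Diophantine Equations and
Diophantine Inequalities}. 2nd ed., Cambridge University Press, 2005.

\bibitem{derksen}
H. Derksen, The $G$-stable rank for tensors and the cap set problem.
{\em Algebra \& Number Theory} {\bf 16} (2022), 1071--1097.

\bibitem{dietmann}
R. Dietmann, Weyl's inequality and systems of forms.
{\em Q. J. Math.} {\bf 66} (2015), 97--110.

\bibitem{DW}
R. Dietmann and T.D. Wooley, Systems of cubic forms: semistability, minimal
models and local solubility. Preprint. (\texttt{arXiv:2612.43720})

\bibitem{EMM}
A. Eskin, G. Margulis and S. Mozes, Upper bounds and asymptotics in a
quantitative version of the Oppenheim conjecture.
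{\em Annals of Math.} {\bf 147} (1998), 93--141.

\bibitem{FR}
M. Fortin and C. Reutenauer, Commutative/noncommutative rank of linear
matrices and subspaces of matrices of low rank.
{\em S\'em. Lothar. Combin.} {\bf 52} (2004), Art. B52f.

\bibitem{HB}
D.R. Heath-Brown, Zeros of systems of $\mathfrak p$-adic quadratic forms.
{\em Compositio Math.} {\bf 146} (2010), 271--287.

\bibitem{kempf}
G.R. Kempf, Instability in invariant theory.
{\em Annals of Math.} {\bf 108} (1978), 299--316.

\bibitem{KY}
W. Kim and K. Yeon, On systems of quadratic forms in many variables.
Preprint. (\texttt{arXiv:2611.40098})

\bibitem{leep}
D. Leep, Systems of quadratic forms.
{\em J. reine angew. Math.} {\bf 350} (1984), 109--116.

\bibitem{martin}
G. Martin, Solubility of systems of quadratic forms.
{\em Bull. London Math. Soc.} {\bf 29} (1997), 385--388.

\bibitem{GIT}
D. Mumford, J. Fogarty and F. Kirwan, {\em Geometric Invariant Theory}.
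3rd ed., Springer-Verlag, 1994.

\bibitem{RM}
S.L. Rydin Myerson, Quadratic forms and systems of forms in many variables.
{\em Invent. Math.} {\bf 213} (2018), 205--235.

\bibitem{schanuel}
S.H. Schanuel, Heights in number fields.
{\em Bull. Soc. Math. France} {\bf 107} (1979), 433--449.

\bibitem{schindler}
D. Schindler, A variant of Weyl's inequality for systems of forms and
applications. {\em Advances in the Theory of Numbers}, 207--218,
Fields Inst. Commun. {\bf 77}, Springer, 2015.

\bibitem{schmidt}
W.M. Schmidt, Simultaneous rational zeros of quadratic forms.
{\em S\'eminaire de Th\'eorie des Nombres, Paris 1980--81}, 281--307,
Progr. Math. {\bf 22}, Birkh\"auser, 1982.

\end{thebibliography}

\end{document}
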